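\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\im}{{\rm i}}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{\bf On the stability of driven Schr\"odinger equations for almost every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study time periodic perturbations, of arbitrary size, of the Laplacian on any flat torus and of the anharmonic oscillator in the plane. We prove that, outside a set of frequencies of Hausdorff dimension zero, the Schr\"odinger equation is reducible, its Floquet spectrum is pure point, and its smooth solutions are bounded in every Sobolev norm. For small quasi-periodic potentials on any flat torus we prove the same for almost every Diophantine frequency. The proof combines a resonant normal form, in the spirit of \cite{BLR22}, with an argument which extends estimates from polynomially long times to all times.
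\end{abstract}

\tableofcontents

\section{Introduction}

We consider the Schr\"odinger equation
\begin{equation}\label{eq}
\im\dot\psi=H(\phi+\omega t)\psi,\qquad H(\phi):=H_0+V(\phi),\qquad \phi\in\T^\nu,\quad \omega\in\R^\nu,
\end{equation}
where $\T=\R/2\pi\Z$, $H_0$ is a quantum integrable Hamiltonian, and $V$ is a self-adjoint operator of lower order. Our two models are
\begin{align}
H_0&=1-\Delta_g\quad\text{on }\T^d,\qquad g\text{ a constant metric},\label{torus}\\
H_0&=1-\tfrac12\Delta+\frac{\|x\|^{2\ell}}{2\ell}\quad\text{on }\R^2,\qquad \ell\in\N,\ \ell\ge2.\label{osc}
\end{align}
The problem of quantum stability goes back to \cite{EV83,Bel85}. It asks whether the forcing can carry a solution to arbitrarily high energies, or whether the Floquet spectrum is pure point and the solutions stay bounded.

For small $V$, KAM theory gives reducibility on a Cantor set of frequencies. For one space dimension see \cite{Bel85,DS96,BG01}. In higher dimension this was proved by Eliasson and Kuksin \cite{EK09} for analytic potentials on the square torus, and later for the harmonic oscillator \cite{GP19} and for Zoll manifolds \cite{FGN20}. In these cases the eigenvalues of $H_0$ form well separated groups. On a general flat torus, and for \eqref{osc}, such a structure is not available, and we know of no reducibility theorem for potentials, however small. (Dense eigenvalue differences were treated in \cite{BLM19} for transport equations, whose perturbations can be made smoothing.)

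Less is known when $V$ has arbitrary size. If $\nu=1$ and the gaps of $H_0$ grow, there is no absolutely continuous spectrum \cite{How89,Nen93,Joy94}, and Howland obtained pure point spectrum by adding infinitely many random parameters. Sobolev norms grow at most like $\jt^\epsilon$ on tori \cite{Bou99b,BM19}, on Zoll manifolds \cite{BGMR21}, and for steep integrable systems, including \eqref{osc} \cite{BL25}. These results leave room for singular continuous spectrum and for unbounded solutions, and the latter do occur for suitably tuned potentials \cite{Bou99a}. To our knowledge, stability for almost every $\omega$ was open even for $-\partial_x^2+c\cos x\cos\omega t$ on the circle with $c$ large.

Here we solve the periodic problem for both models, with no smallness assumption. For each $V$, equation \eqref{eq} is reducible and its smooth solutions are bounded, except for a set of frequencies of Hausdorff dimension zero. In fact we show that, outside such a set, a bound $\jt^\epsilon$ \emph{always} improves to boundedness. We also prove reducibility for small smooth quasi-periodic potentials on every flat torus, for almost every frequency in a given Diophantine class.

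We start from the method used by Bambusi, Langella and Rouveyrol \cite{BLR22} for the eigenvalues of time independent perturbations of \eqref{osc}. One removes only the nonresonant part of the perturbation, to all orders, and then returns to the exact operator through quasimodes. Three new difficulties arise:
\begin{itemize}
\item[(1)] we must control all the solutions, so the resonant modes cannot be discarded;
\item[(2)] if $V$ is large, the low modes are out of reach of perturbation theory;
\item[(3)] a normal form describes the dynamics only for finite times.
\end{itemize}
For (1) we use Bourgain's clusters \cite{Bou99b,BM19}. When $\nu\ge2$ we also remove resonances by time dependent phases, as Eliasson \cite{Eli92} and Krikorian \cite{Kri99} did in finite dimension. For (2) and (3) we compare the Floquet exponents of two truncations of \eqref{eq}. This step is modelled on the theory of Anderson localization: see the two-box argument of \cite{vDK89}, the elimination of double resonances by varying the frequency in \cite{BG00}, and the passage from slow transport to localization in \cite{GK04}.

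The proofs for tori are self-contained. For \eqref{osc} we quote the finite time estimate of \cite{BL25}.

\section{Main results}

\subsection{Setting}

Let $H_0\ge1$ be a self-adjoint operator with compact resolvent on an infinite dimensional Hilbert space $\cH$. Its spectral projectors are denoted by $P_I$, $P_{\le E}$, $P_{>E}$. For $s\ge0$ put $\cH^s:=D(H_0^s)$, $\|u\|_s:=\|H_0^su\|$, and let $\cH^\infty:=\bigcap_s\cH^s$. The norm of an operator from $\cH^s$ to $\cH^{s'}$ is $\|\cdot\|_{s,s'}$. We assume:
\begin{itemize}
\item[(H1)] $\operatorname{rank}P_{\le E}\le CE^{d_0}$ for some $d_0$ and all $E\ge1$;
\item[(H2)] $V(\phi)$ is symmetric and, for some $\beta\in[0,1)$, it belongs to $C^\infty(\T^\nu;\mathcal B(\cH^{s+\beta},\cH^s))$ for every $s\ge0$.
\end{itemize}
Then \eqref{eq} has a unitary propagator $U(t,\phi)$ from time $0$ to time $t$. The Floquet operator $K:=-\im\omega\cdot\partial_\phi+H(\phi)$ on $L^2(\T^\nu;\cH)$ satisfies
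\begin{equation}\label{howland}
(e^{-\im tK}f)(\phi+\omega t)=U(t,\phi)f(\phi).
\end{equation}
For \eqref{torus} with a real potential $V\in C^\infty(\T^\nu\times\T^d)$, both assumptions hold and $\cH^s=H^{2s}(\T^d)$. In this case $U(t,\phi)$ is strongly continuous on each $\cH^s$, and bounded there uniformly for bounded $t$.

\begin{definition}\label{def.red}
Equation \eqref{eq} is \emph{reducible} if there are $\zeta_j\in\R$ and $\Phi_j\in C^\infty(\T^\nu;\cH^\infty)$, $j\in\N$, such that $\{\Phi_j(\phi)\}_j$ is an orthonormal basis of $\cH$ for every $\phi$, and
\begin{equation}\label{floquet}
U(t,\phi)\Phi_j(\phi)=e^{-\im\zeta_jt}\Phi_j(\phi+\omega t).
\end{equation}
It is \emph{reducible without loss} if, in addition, for every $s\ge0$,
\begin{equation}\label{noloss}
\sup_{t,\phi}\|U(t,\phi)\|_{s,s}<\infty,\qquad
\Big\|\sum_jc_j\Phi_j(\phi)\Big\|_s^2\simeq\sum_j|c_j|^2\|\Phi_j(0)\|_s^2,
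\end{equation}
uniformly in $\phi$ and in the finitely supported sequence $c$.
\end{definition}

In the coordinates $c_j$ a reducible equation reads $\im\dot c_j=\zeta_jc_j$. Thus its solutions are almost periodic in $\cH$, and $K$ has pure point spectrum, with eigenvalues $\zeta_j+\omega\cdot l$, $l\in\Z^\nu$.

We write $O(L^{-\infty})$ for a quantity bounded by $C_NL^{-N}$ for every $N$. Unless otherwise stated, constants may depend on $H_0,V,\omega$, but never on $t$ or $\phi$.

\subsection{Periodic forcing}

\begin{theorem}\label{th.torus}
Let $H_0$ be given by \eqref{torus}, with $d\ge1$ and $g$ arbitrary, and let $V\in C^\infty(\T\times\T^d;\R)$. For all $\omega>0$ outside a set of Hausdorff dimension zero, \eqref{eq} is reducible without loss.
\end{theorem}

The next result does not require integrability.

\begin{theorem}\label{th.abs}
Let $\nu=1$ and assume (H1), (H2). There is a set $\mathcal E\subset(0,\infty)$ of Hausdorff dimension zero with the following property. Let $\omega\notin\mathcal E$, and suppose that
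\begin{equation}\label{teps}
\sup_\phi\|U(t,\phi)\|_{s,s}\le C_{s,\epsilon}\jt^\epsilon\qquad\forall s,\epsilon>0,\ t\in\R.
\end{equation}
Then \eqref{eq} is reducible, and
\begin{equation}\label{bounded}
\sup_{t,\phi}\|U(t,\phi)\|_{s+\epsilon,s}<\infty\qquad\forall s,\epsilon>0.
\end{equation}
\end{theorem}

Now let $H_0$ be given by \eqref{osc}. Let $V(\phi)$ be the Weyl quantization of a real smooth symbol $v$ such that, for some $\beta\in[0,1)$ and all $j\in\N$, $m_1,m_2\in\N^2$,
\begin{equation}\label{symbol}
|\partial_\phi^j\partial_x^{m_1}\partial_\xi^{m_2}v(\phi,x,\xi)|\le C_{j,m_1,m_2}\big(1+\|x\|^{2\ell}+\|\xi\|^2\big)^{\beta-\frac{|m_1|+\ell|m_2|}{2\ell}}.
\end{equation}
These are the perturbations of \cite{BLR22}, with a smooth dependence on $\phi\in\T$. Assumptions (H1), (H2) follow from the calculus of \cite{HR82}. The theorem of Bambusi and Langella on the planar anharmonic oscillator \cite{BL25} states that, for real symbols obeying \eqref{symbol} with $\phi$ replaced by $t\in\R$, the propagator from time $t'$ to time $t$ has norm at most $C_{s,\epsilon}\langle t-t'\rangle^\epsilon$ on $\cH^s$, for all $s,\epsilon>0$. So \eqref{teps} holds for every $\omega$, and Theorem \ref{th.abs} gives the following.

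\begin{corollary}\label{cor.osc}
Assume \eqref{osc} and \eqref{symbol}. For all $\omega>0$ outside a set of Hausdorff dimension zero, \eqref{eq} is reducible and \eqref{bounded} holds.
\end{corollary}

\begin{remark}
Corollary \ref{cor.osc} covers every real polynomial in $x$ of degree less than $2\ell$ with smooth periodic coefficients. Theorem \ref{th.torus} covers any finite number of particles on a torus, with smooth interactions of any strength. Theorem \ref{th.abs} applies equally to the other systems for which \eqref{teps} is known, such as those of \cite{BGMR21,BL25}.
\end{remark}

\subsection{Quasi-periodic forcing}

Let $|\cdot|$ be the sup norm on integer vectors. For $\alpha\in(0,1)$ and $\tau>\nu-1$ put
$$
DC_{\alpha,\tau}:=\{\omega\in\R^\nu:\ \alpha|l|^{-\tau}\le|\omega\cdot l|\le\alpha^{-1}|l|\quad\forall l\in\Z^\nu\setminus\{0\}\}.
$$
As $\alpha\to0$ these sets exhaust $\R^\nu$ up to a null set. For $V\in C^\infty(\T^\nu\times\T^d)$ put $[V]_s:=\sum_z(1+|z|)^s|\hat V(z)|$.

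\begin{theorem}\label{th.qp}
Let $H_0$ be given by \eqref{torus}, with $d\ge 1$ and $g$ arbitrary. There exist $s_0=s_0(\nu,d,g,\tau)$ and $\epsilon_0=\epsilon_0(\nu,d,g,\tau,\alpha)>0$ such that, if $V\in C^\infty(\T^\nu\times\T^d;\R)$ and $[V]_{s_0}\le\epsilon_0$, then \eqref{eq} is reducible without loss for almost every $\omega\in DC_{\alpha,\tau}$.
\end{theorem}

\begin{remark}
Even on the square torus this differs from \cite{EK09}: the potential need not be analytic, and only a null subset of $DC_{\alpha,\tau}$ is removed. On the other hand, we do not claim that the change of basis is close to the identity. In all our results the exceptional set depends on $V$. We prove nothing about large quasi-periodic potentials.
\end{remark}

\section{Scheme of the proof}

On a torus, $K$ is a perturbation of a diagonal matrix with entries $\omega\cdot l+\lambda_a$. To eliminate a matrix element of $V$ one divides it by $\omega\cdot l+\lambda_a-\lambda_b$. Following \cite{BLR22}, we do so only where this divisor is large, and we keep the other terms in the normal form. Those terms couple only modes in the same small cluster. It follows that a state of energy $E$ needs a time longer than any power of $E$ to double its energy. For $\nu\ge2$ we repeat the construction at increasing scales, so as to confine the index $l$ as well. This is done in Section \ref{sec.nf}.

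Next take $\nu=1$, and consider one state of energy less than $E$ and one of energy about $10E$. For times up to $E^N$ each of them follows a finite dimensional truncation of \eqref{eq}. Suppose that the eigenphases of the two truncations are at distance at least $E^{-M}$. Then the two states have essentially disjoint spectral supports for the \emph{exact} dynamics, so the first can never evolve into the second. This is the content of Section \ref{sec.spec}.

Finally, the derivative of an eigenphase with respect to the period is the mean energy of the corresponding solution. Low and high eigenphases therefore cross transversally, whatever the size of $V$. This gives the measure estimates of Section \ref{sec.meas}. They concern only the truncations, so we never need to know how the normal form depends on $\omega$.

\section{Clusters and matrices on flat tori}

In this section and the next, $H_0$ is given by \eqref{torus}. Its eigenvalues are $\lambda_a=1+|a|_g^2$, $a\in\Z^d$, where $|\cdot|_g$ is the dual Euclidean norm. The following lemma is due to Bourgain \cite{Bou99b}, and to Berti and Maspero \cite{BM19} for general $g$. Appendix \ref{app} contains a proof.

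\begin{lemma}\label{cluster}
There is $C_0=C_0(d,g)\ge1$ such that the following holds for every $N\ge2$. Join $a,b\in\Z^d$ whenever $|a-b|+|\lambda_a-\lambda_b|\le N$. Then every connected component has cardinality and diameter at most $N^{C_0}$.
\end{lemma}

Put $n:=\nu+d$, and identify $L^2(\T^\nu\times\T^d)$ with $\ell^2(\Z^n)$, with basis $\delta_{(l,a)}$. If $\mu=(\mu_a)$ is a real sequence with $\mu-\lambda$ bounded, let $D_\mu$ be the diagonal operator with entries $\omega\cdot l+\mu_a$. All these operators have the same domain, and $K=D_\lambda+V$.

\begin{definition}
For $\sigma\ge0$, $\mathcal A_\sigma$ is the space of operators $A$ whose matrix element from $(l',b)$ to $(l'+l,a)$ is a number $A_{ab}(l)$ independent of $l'$, and for which
$$
|A|_\sigma:=\sum_{(l,k)\in\Z^n}e^{\sigma|(l,k)|}\sup_b|A_{b+k,b}(l)|<\infty.
$$
We split $A=A^{\le L}+A^{>L}$ according to whether $|(l,k)|\le L$ or $|(l,k)|>L$.
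\end{definition}

The space $\mathcal A_\sigma$ is a Banach algebra, and $\|A\|\le|A|_\sigma=|A^*|_\sigma$. For $\sigma'\le\sigma$ and $\Lambda_1,\Lambda_2\subset\Z^n$,
\begin{equation}\label{tails}
|A^{>L}|_{\sigma'}\le e^{-(\sigma-\sigma')L}|A|_\sigma,\qquad
\|1_{\Lambda_1}A1_{\Lambda_2}\|\le e^{-\sigma\dist(\Lambda_1,\Lambda_2)}|A|_\sigma.
\end{equation}
For the potential we have $|V^{\le L}|_{1/L}\le e[V]_0$ and $|V^{>L}|_0\le L^{-s}[V]_s$.

\begin{lemma}\label{transport}
Let $W\in\mathcal A_\sigma$ be unitary, and let $K'$ be self-adjoint with $\|W^*KW-K'\|\le\delta$. Let $\Lambda_i'$ be the $\rho/3$-neighborhood of $\Lambda_i$. If $1_{\Lambda_1'}e^{-\im tK'}1_{\Lambda_2'}=0$, then
$$
\|1_{\Lambda_1}e^{-\im tK}1_{\Lambda_2}\|\le2|W|_\sigma e^{-\sigma\rho/3}+\delta|t|.
$$
\end{lemma}

\begin{proof}
By Duhamel's formula, $\|e^{-\im tK}-We^{-\im tK'}W^*\|\le\delta|t|$. By \eqref{tails}, inserting $1_{\Lambda_1'}$ and $1_{\Lambda_2'}$ on the two sides of $e^{-\im tK'}$ costs at most $|W|_\sigma e^{-\sigma\rho/3}$ each.
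\end{proof}

\section{The normal form lemma}\label{sec.nf}

Given $\mu$ and $\Gamma>0$, call $(a,b,l)$ \emph{resonant} if $|\omega\cdot l+\mu_a-\mu_b|<\Gamma$. We write $A=A^{(res)}+A^{(nr)}$ for the corresponding splitting of the entries. It preserves self-adjointness and does not increase $|\cdot|_\sigma$. The next lemma is a matrix counterpart of the normal form lemma of \cite{BLR22}. We sum the iteration by a fixed point, as in \cite{HY12}.

\begin{lemma}[Normal form]\label{nf}
Let $R=R^*\in\mathcal A_\sigma$ and $\Gamma\ge100|R|_\sigma$. There is a unitary $W$ with $|W|_\sigma\le2$ such that
$$
W^*(D_\mu+R)W=D_\mu+Z,\qquad Z=Z^*=Z^{(res)},\qquad |Z|_\sigma\le2|R|_\sigma.
$$
\end{lemma}

\begin{proof}
Put $r:=|R|_\sigma$, and consider the complete metric space of all $Y=Y^*=Y^{(nr)}$ with $|Y|_\sigma\le2r$. For such a $Y$, the homological equation $[D_\mu,G]=Y$ is solved by
$$
G_{ab}(l):=\frac{Y_{ab}(l)}{\omega\cdot l+\mu_a-\mu_b}
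$$
on nonresonant entries, with $G_{ab}(l):=0$ otherwise. We have $G^*=-G$ and $|G|_\sigma\le|Y|_\sigma/\Gamma\le1/50$. Since $[D_\mu,G]$ is bounded, $e^{\pm G}$ preserve the domain of $D_\m\relax\mu$, and
\begin{gather*}
e^{-G}(D_\mu+R)e^G=D_\mu+Y+R+\mathcal Q(Y),\\
\mathcal Q(Y):=\sum_{p\ge1}\frac{(-\ad_G)^pY}{(p+1)!}+\sum_{p\ge1}\frac{(-\ad_G)^pR}{p!}.
\end{gather*}
The map $\ad_G$ has norm at most $1/25$ on $\mathcal A_\sigma$. Hence $|\mathcal Q(Y)|_\sigma\le3r(e^{1/25}-1)\le r$, and
$$
|\mathcal Q(Y)-\mathcal Q(Y')|_\sigma\le\Big(e^{1/25}-1+\frac{6r}{\Gamma}e^{1/25}\Big)|Y-Y'|_\sigma\le\tfrac12|Y-Y'|_\sigma.
$$
So $Y\mapsto-(R+\mathcal Q(Y))^{(nr)}$ is a contraction of our space into itself. At its fixed point take $W:=e^G$ and $Z:=(R+\mathcal Q(Y))^{(res)}$.
\end{proof}

\subsection{Potentials of arbitrary size}

One application of the lemma gives the following form of the estimates of \cite{Bou99b,BM19}.

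\begin{proposition}\label{slow1}
For every $\omega$ and every real smooth $V$,
$$
\|P_{>2E}U(t,\phi)P_{\le E}\|\le\jt\,O(E^{-\infty}),\qquad E\ge1.
$$
\end{proposition}

\begin{proof}
We may assume that $E$ is large. The sets $\Lambda_1:=\Z^\nu\times\{\lambda_a>2E\}$ and $\Lambda_2:=\Z^\nu\times\{\lambda_a\le E\}$ are at distance at least $\rho:=c\sqrt E$. Define $L$ by $L^{3C_0+1}=\rho$. Apply Lemma \ref{nf} with
$$
\mu=\lambda,\qquad R=V^{\le L},\qquad\sigma=1/L,\qquad\Gamma=100e[V]_0+1,
$$
and put $K':=D_\lambda+Z^{\le L^2}$. By \eqref{tails},
$$
\|W^*KW-K'\|\le|Z^{>L^2}|_0+|V^{>L}|_0=O(L^{-\infty}).
$$
If $Z^{\le L^2}_{ab}(l)\ne0$, then $(a,b,l)$ is resonant and $|(l,a-b)|\le L^2$. Hence $|a-b|+|\lambda_a-\lambda_b|\le L^3$ for $L$ large. So $K'$ commutes with $1_{\Z^\nu\times\mathcal C}$ for each component $\mathcal C$ of Lemma \ref{cluster} with $N=L^3$. These components have diameter at most $L^{3C_0}<\rho/3$. The conclusion follows from Lemma \ref{transport} and \eqref{howland}.
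\end{proof}

\subsection{Small quasi-periodic potentials}

Fix
$$
\kappa:=3C_0+3,\qquad q:=(\tau+1)(3C_0+2)+1,\qquad s_0:=\kappa(q+2n+3).
$$
Let $L_0$ be large in terms of $\nu,d,g,\tau,\alpha$. Put $L_{j+1}:=L_j^\kappa$ and $\epsilon_0:=L_0^{-q}/e$.

\begin{lemma}\label{almost}
Let $\omega\in DC_{\alpha,\tau}$ and $[V]_{s_0}\le\epsilon_0$. For every $j\ge0$ there are a unitary $W_j$, a real sequence $\mu^{(j)}$ and a self-adjoint $R_j$ such that
\begin{gather}
W_j^*(D_\lambda+V^{\le L_j})W_j=D_{\mu^{(j)}}+R_j,\label{ind1}\\
|W_j|_{1/L_j}\le L_j^{n+1},\qquad\sup_a|\mu_a^{(j)}-\lambda_a|\le L_j,\qquad|R_j|_{1/L_j}\le L_j^{-q}.\label{ind2}
\end{gather}
Moreover $|R_j|_{1/L_j}=O(L_j^{-\infty})$.
\end{lemma}

\begin{proof}
For $j=0$ take $W_0=1$, $\mu^{(0)}=\lambda$ and $R_0=V^{\le L_0}$. Assume \eqref{ind1} and \eqref{ind2} at step $j$, and write $L=L_j$, $L_+=L_{j+1}$, $\mu=\mu^{(j)}$. All the inequalities below hold once $L_0$ is large.

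Apply Lemma \ref{nf} to $D_\mu+R_j$ with $\sigma=1/L$ and $\Gamma=100L^{-q}\le1$. We obtain $W$ and $Z$. Put $Z':=Z^{\le L^2}$.

\emph{Clusters.} Join $a$ and $b$ if $Z'_{ab}(l)\ne0$ for some $l$. In that case
$$
|a-b|+|\lambda_a-\lambda_b|\le L^2+\alpha^{-1}L^2+2L+1\le L^3.
$$
By Lemma \ref{cluster}, the components of this graph have cardinality and diameter at most $m:=L^{3C_0}$. Note that $mL^2=L_+/L$.

\emph{Elimination of time.} Choose a root $a_0$ in each component. For $a$ in that component choose a path $a_0,\dots,a_h=a$ with $h<m$ and $Z'_{a_{i+1}a_i}(l_i)\ne0$. Put $p_a:=\sum_il_i$. Since $Z'$ is resonant,
$$
|p_a|\le mL^2,\qquad|\omega\cdot p_a+\mu_a-\mu_{a_0}|\le m\Gamma.
$$
Whenever $Z'_{ab}(l)\ne0$, the vector $l':=l-p_a+p_b$ therefore satisfies
$$
|l'|\le3mL^2,\qquad|\omega\cdot l'|\le3m\Gamma<\alpha(3mL^2)^{-\tau},
$$
by the choice of $q$. The Diophantine condition forces $l'=0$.

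Define the unitary $\Theta_1$ by $\Theta_1\delta_{(l,a)}:=\delta_{(l+p_a,a)}$. Then
$$
\Theta_1^*(D_\mu+Z')\Theta_1=D_{\mu'}+Z^\circ,\qquad\mu'_a:=\mu_a+\omega\cdot p_a.
$$
Here $Z^\circ_{ab}(l)=Z'_{ab}(l+p_a-p_b)$ vanishes unless $l=0$ and $a,b$ lie in the same component. Also $\|Z^\circ\|\le1$.

Diagonalize the Hermitian matrix $\operatorname{diag}(\mu')+Z^\circ$ on each component by a unitary matrix independent of $l$. Call $\Theta_2$ the direct sum of these matrices, and put $\Theta:=\Theta_1\Theta_2$. Thus
$$
\Theta^*(D_\mu+Z')\Theta=D_{\mu^{(j+1)}}.
$$
By min-max we can order the eigenvalues so that $|\mu^{(j+1)}_a-\mu'_a|\le1$. Then
$$
|\mu^{(j+1)}_a-\lambda_a|\le L+\alpha^{-1}L_+/L+1\le L_+.
$$

\emph{Estimates.} The entries of $\Theta$ have modulus at most $1$ and vanish for $|(l,k)|>L_+/L$. So $|\Theta|_{1/L_+}\le e(3L_+/L)^n$, and $W_{j+1}:=W_jW\Theta$ satisfies
$$
|W_{j+1}|_{1/L_+}\le2e\,3^nL\,L_+^n\le L_+^{n+1}.
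$$
Equation \eqref{ind1} holds at step $j+1$ with
$$
R_{j+1}:=\Theta^*Z^{>L^2}\Theta+W_{j+1}^*\big(V^{\le L_+}-V^{\le L}\big)W_{j+1}.
$$
By \eqref{tails}, $|Z^{>L^2}|_{1/L_+}\le e^{-L/2}$. Hence, for every $s$,
$$
|R_{j+1}|_{1/L_+}\le L_+^{2n+2}\big(e^{-L/2}+eL^{-s}[V]_s\big).
$$
For $s=s_0$ the right hand side is at most $L_+^{-q}$, which closes the induction. Since $s$ is arbitrary and $L_+=L^\kappa$, the last assertion follows too.
\end{proof}

\begin{corollary}\label{slow2}
Under the assumptions of Lemma \ref{almost}, if $\dist(\Lambda_1,\Lambda_2)\ge\rho$, then
$$
\|1_{\Lambda_1}e^{-\im tK}1_{\Lambda_2}\|\le\jt\,O(\rho^{-\infty}),
$$
uniformly in $\Lambda_1,\Lambda_2\subset\Z^n$.
\end{corollary}

\begin{proof}
For $\rho$ large choose $j$ with $\rho^{1/(2\kappa)}<L_j\le\rho^{1/2}$. Apply Lemma \ref{transport} with $W=W_j$, $\sigma=1/L_j$ and the diagonal operator $K'=D_{\mu^{(j)}}$. Here $\delta\le|R_j|_0+|V^{>L_j}|_0=O(\rho^{-\infty})$.
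\end{proof}

\section{Spectral result}\label{sec.spec}

\subsection{From finite to infinite times}

Let $\mathbb G$ be $\R$ or $\Z$, and let $S(t)$, $t\in\mathbb G$, be a strongly continuous unitary group on a Hilbert space. We denote by $S'$ the set of all operators $B$ with $\|B\|\le1$ which commute with every $S(t)$. It contains the $S(t)$ themselves, and the orthogonal projector on any family of eigenvectors. All our estimates are uniform in $B\in S'$.

\begin{lemma}\label{decouple}
For $i=1,2$, let $K_i$ be a Hermitian operator on a finite dimensional subspace, and let $P_i$ be an orthogonal projector with range in that subspace. Assume that
\begin{equation}\label{approx}
\|(S(t)-e^{-\im tK_i})P_i\|\le\delta\jt^2\qquad\forall t\in\mathbb G,\quad i=1,2.
\end{equation}
Assume also that the spectra of $K_1$ and $K_2$ are at distance at least $\eta\in(0,1]$, modulo $2\pi$ if $\mathbb G=\Z$. Then, with $C$ an absolute constant,
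$$
\|P_2BP_1\|\le C\delta\eta^{-2}\qquad\forall B\in S'.
$$
\end{lemma}

\begin{proof}
For every $t$ we have $P_2BP_1=(S(t)P_2)^*BS(t)P_1$. So $P_2BP_1$ differs by at most $2\delta\jt^2$ from
$$
A(t):=(e^{-\im tK_2}P_2)^*B\,e^{-\im tK_1}P_1.
$$
This is a trigonometric polynomial in $t$. Its frequencies are differences of an eigenvalue of $K_2$ and an eigenvalue of $K_1$.

Fix a Schwartz function $f$ with $\hat f(0)=1$ and $\operatorname{supp}\hat f\subset(-1,1)$. Integrate over $\mathbb G$ against $\eta f(\eta t)$, using Poisson summation if $\mathbb G=\Z$. The constant $P_2BP_1$ is reproduced, $A(t)$ gives zero, and the error gives at most $C\delta\eta^{-2}$.
\end{proof}

We will check \eqref{approx} by means of the following remark.

\begin{remark}\label{duhamel}
Let $u$ solve $\im\dot u=A(t)u$, with $A(t)$ self-adjoint. Let $\tilde P$ be a finite rank orthogonal projector with range in the domain of $A(t)$, and with $u(0)=\tilde Pu(0)$. Suppose that
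$$
\|(1-\tilde P)A(t)\tilde P\|\le C_*,\qquad\|(1-\tilde P)u(t)\|\le\delta\jt.
$$
Then $\tilde Pu$ solves the equation with Hamiltonian $\tilde PA(t)\tilde P$ up to an error of norm at most $C_*\delta\jt$. So the solution $\tilde u$ of that truncated equation with $\tilde u(0)=u(0)$ satisfies $\|u(t)-\tilde u(t)\|\le(1+C_*)\delta\jt^2$.
\end{remark}

Three elementary lemmas turn such estimates into the properties of Definition \ref{def.red}.

\begin{lemma}\label{sobolev}
Suppose that $\|B\|\le1$ and that, for some $C,\gamma\ge1$,
$$
\|P_{>CE^\gamma}BP_{\le E}\|=O(E^{-\infty}).
$$
Then $\|Bu\|_s\le C_s\|u\|_{\gamma s}$ for all $s\ge0$, where $C_s$ depends only on $s$ and on the constants in the assumption. The same holds on $L^2(\T^\nu;\cH)$.
\end{lemma}

\begin{proof}
We have $\|P_{>CE^\gamma}Bu\|\le\|P_{>E}u\|+O(E^{-\infty})\|u\|$. Insert this, after the change of variable $E'=CE^\gamma$, in
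$$
\|w\|_s^2=\|w\|^2+2s\int_1^\infty (E')^{2s-1}\|P_{>E'}w\|^2\,dE',\qquad w=Bu.\qedhere
$$
\end{proof}

\begin{lemma}\label{pp}
Let $X\ge1$ be self-adjoint with compact resolvent. Suppose that $\sup_{B\in S'}\|X^sB\psi\|<\infty$ for all $s$ and all $\psi$ in a dense set. Then $S$ has pure point spectrum, and its eigenvectors lie in $\bigcap_sD(X^s)$.
\end{lemma}

\begin{proof}
The orbit of such a $\psi$ is precompact, so $\psi$ has no continuous component by the RAGE theorem (see \cite{EV83}). Given an eigenvector, take for $B$ the projector on it, and choose $\psi$ with $B\psi\ne0$.
\end{proof}

\begin{lemma}\label{riesz}
Suppose that \eqref{eq} is reducible, that $\omega$ is rationally independent, and that $\sup_{t,\phi}\|U(t,\phi)\|_{s,s}<\infty$ for all $s$. For finite $J\subset\N$ let $\Pi_J(\phi)$ be the orthogonal projector on the span of $\{\Phi_j(\phi)\}_{j\in J}$. If $\sup_J\|\Pi_J(0)\|_{s,s}<\infty$ for all $s$, then \eqref{eq} is reducible without loss.
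\end{lemma}

\begin{proof}
The involutions $1-2\Pi_J(0)$ are uniformly bounded on $\cH^s$. So changing the signs of the $c_j$ changes $\|\sum c_j\Phi_j(0)\|_s^2$ by a bounded factor. Averaging over all signs gives \eqref{noloss} at $\phi=0$. By \eqref{floquet} and the bound on $U$ it holds at $\phi=\omega t$, uniformly in $t$. By density it holds for every $\phi$.
\end{proof}

\subsection{The periodic case}

Let $\nu=1$, assume (H1) and (H2), and put $T:=2\pi/\omega$, $\cM:=U(T,0)$. For a bounded interval $I$, let $H_I(\phi):=P_IH(\phi)P_I$, acting on the range of $P_I$. Let $\cM_I$ be the propagator of $\im\dot u=H_I(\omega t)u$ from time $0$ to time $T$.

By (H2), $V$ is $H_0$-bounded with relative bound zero. Hence $\pm V(\phi)\le\frac14H_0+C_1$ as forms, for some $C_1$. Fix $j_0\ge3$ with $\frac7{16}2^{j_0}\ge2C_1+1$.

\begin{definition}\label{nr1}
A frequency $\omega>0$ is \emph{nonresonant} if there is $M\in\N$ such that, for all but finitely many pairs of integers $k>j\ge j_0$, the eigenphases of $\cM_{[1,2^{j-2}]}$ and those of $\cM_{(2^j,2^k]}$ are at distance at least $2^{-Mk}$ modulo $2\pi$. We denote by $\mathcal E$ the set of the remaining frequencies.
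\end{definition}

\begin{proposition}\label{periodic}
Let $\omega\notin\mathcal E$ and $\gamma\ge1$. Assume that $U(t,\phi)$ is bounded on each $\cH^s$, uniformly for bounded $t$, and that
\begin{equation}\label{slow}
\|P_{>2E^\gamma}U(t,\phi)P_{\le E}\|\le\jt\,O(E^{-\infty}).
\end{equation}
Then \eqref{eq} is reducible, and $\sup_{t,\phi}\|U(t,\phi)\|_{\gamma^2s,s}<\infty$ for all $s$. If $\gamma=1$, it is reducible without loss.
\end{proposition}

\begin{proof}
Let $S(t):=\cM^t$, $t\in\Z$, and put $F(E):=2E^\gamma$. For $j$ large define $E_j$ by $F(E_j)=2^{j-2}$. Let $k$ be the least integer with $2^k\ge F(F(2^{j+1}))$, so that $j<k\le Cj$. Put
\begin{align*}
P_1&:=P_{\le E_j},&\tilde P_1&:=P_{[1,2^{j-2}]},\\
P_2&:=P_{(F(2^j),F(2^{j+1})]},&\tilde P_2&:=P_{(2^j,2^k]}.
\end{align*}
We claim that
\begin{equation}\label{stay}
\|(1-\tilde P_i)U(t,0)P_i\|\le\jt\,O\big((2^j)^{-\infty}\big),\qquad i=1,2.
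\end{equation}
For $i=1$ this is \eqref{slow}, and so is the bound on $P_{>2^k}U(t,0)P_2$. For the remaining term we take adjoints:
$$
\|P_{\le2^j}U(t,0)P_2\|\le\|P_{>F(2^j)}U(-t,\omega t)P_{\le2^j}\|,
$$
and \eqref{slow} applies again.

We have $\|(1-\tilde P_i)H(\phi)\tilde P_i\|\le\|V(\phi)\tilde P_i\|\le C2^k$. So Remark \ref{duhamel} and \eqref{stay} give \eqref{approx} with $\delta=O((2^j)^{-\infty})$, where $e^{-\im K_1}$ and $e^{-\im K_2}$ are the two matrices of Definition \ref{nr1}. Since $\omega\notin\mathcal E$, Lemma \ref{decouple} applies for large $j$ with $\eta=2^{-Mk}\ge2^{-CMj}$. Thus
\begin{equation}\label{dyadic}
\|P_{(F(2^j),F(2^{j+1})]}BP_{\le E_j}\|=O\big((2^j)^{-\infty}\big),\qquad B\in S'.
\end{equation}
Given $E$ large, sum \eqref{dyadic} over all $j$ with $E_j\ge E$. The first such $j$ satisfies $8E^\gamma\le2^j<16E^\gamma$. Hence
$$
\|P_{>CE^{\gamma^2}}BP_{\le E}\|=O(E^{-\infty}),
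$$
and Lemma \ref{sobolev} gives
\begin{equation}\label{commutant}
\sup_{B\in S'}\|B\|_{\gamma^2s,s}<\infty\qquad\forall s\ge0.
\end{equation}
Every $U(t,\phi)$ has the form $U(t_1,0)\cM^pU(t_2,0)^{-1}$ with $p\in\Z$ and $t_1,t_2\in[0,T)$. This proves the bound on $U$.

By \eqref{commutant} and Lemma \ref{pp} with $X=H_0$, there is an orthonormal basis of vectors $\Phi_j(0)\in\cH^\infty$ with $\cM\Phi_j(0)=e^{-\im\zeta_jT}\Phi_j(0)$. The formula
$$
\Phi_j(\omega t):=e^{\im\zeta_jt}U(t,0)\Phi_j(0)
$$
defines functions on $\T$ which satisfy \eqref{floquet} and form an orthonormal basis at each point. They are continuous in $\cH$ and bounded in every $\cH^s$, hence continuous in every $\cH^s$. They are then smooth, by \eqref{eq} and (H2).

Finally $\Pi_J(0)\in S'$. So if $\gamma=1$, \eqref{commutant} allows us to apply Lemma \ref{riesz}.
\end{proof}

\subsection{The quasi-periodic case}

We return to \eqref{torus}. For a finite set $Q\subset\Z^n$ let $K_Q:=1_QK1_Q$, acting on $\ell^2(Q)$. Let $Q(z,\rho):=\{z'\in\Z^n:|z'-z|\le\rho\}$. Given $(l,a,b)\in\Z^\nu\times\Z^d\times\Z^d$, put
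$$
r:=1+|l|+|a|+|b|.
$$

\begin{definition}\label{nr2}
$\Omega$ is the set of $\omega\in\R^\nu$ such that, for all but finitely many $(l,a,b)$ with $l\ne0$, the spectra of $K_{Q((0,a),|l|/3)}$ and $K_{Q((l,b),|l|/3)}$ are at distance at least $r^{-4n-1}$.
\end{definition}

\begin{proposition}\label{quasi}
If $\omega\in\Omega\cap DC_{\alpha,\tau}$ and $[V]_{s_0}\le\epsilon_0$, then \eqref{eq} is reducible without loss.
\end{proposition}

\begin{proof}
Let $S(t):=e^{-\im tK}$, $t\in\R$.

\emph{Matrix elements.} We claim that, uniformly in $B\in S'$ and $l'\in\Z^\nu$,
\begin{equation}\label{entries}
|\langle\delta_{(l'+l,b)},B\delta_{(l',a)}\rangle|=O(r^{-\infty})\qquad\text{if }|l|\ge r^{1/2}\text{ or }|b|_g\ge2|a|_g.
\end{equation}
Conjugation by $e^{\im l'\cdot\phi}$ adds a constant to $K$, so it preserves $S'$. We may therefore take $l'=0$. We may also assume that $r$ is large. By Corollary \ref{slow2} and Remark \ref{duhamel}, uniformly in $z$,
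$$
\|(e^{-\im tK}-e^{-\im tK_{Q(z,\rho)}})\delta_z\|\le\jt^2O(\rho^{-\infty}).
$$
We apply Lemma \ref{decouple} to the projectors on $\delta_{(0,a)}$ and $\delta_{(l,b)}$, with cubes of radius $\rho$ centered at these two points.

If $|l|\ge r^{1/2}$, take $\rho=|l|/3$. Since $\omega\in\Omega$, we can take $\eta=r^{-4n-1}$.

If $|l|<r^{1/2}$ and $|b|_g\ge2|a|_g$, take $\rho=r^{1/2}$. Now $|b|_g\simeq r$. The entries of $D_\lambda$ are at most $\frac14|b|_g^2+O(r^{3/2})$ on the first cube, and at least $|b|_g^2-O(r^{3/2})$ on the second. Since $V$ is bounded, we can take $\eta=1$.

In both cases we obtain \eqref{entries}.

\emph{Sobolev bounds.} If $\lambda_b>4E$ and $\lambda_a\le E$, then $|b|_g\ge2|a|_g$ and $r\ge c\sqrt E$. So \eqref{entries} and Schur's test give $\|P_{>4E}BP_{\le E}\|=O(E^{-\infty})$. By Lemma \ref{sobolev},
\begin{equation}\label{ext}
S'\text{ is a bounded set of operators on }L^2(\T^\nu;\cH^s),\qquad\forall s\ge0.
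\end{equation}
Together with \eqref{howland} and the strong continuity in $\phi$, this gives $\sup_{t,\phi}\|U(t,\phi)\|_{s,s}<\infty$.

\emph{Floquet basis.} For fixed $z$, estimate \eqref{entries} covers all but finitely many components of $B\delta_z$. Hence
\begin{equation}\label{decay}
\sup_{B\in S'}|\langle\delta_{z'},B\delta_z\rangle|\le C_{z,N}(1+|z'|)^{-N}\qquad\forall N.
\end{equation}
Apply Lemma \ref{pp}, with $X$ the multiplication by $1+|z'|$. We find that $K$ has pure point spectrum, with eigenfunctions in $C^\infty(\T^\nu\times\T^d)$.

Multiplication by $e^{\im l\cdot\phi}$ maps the eigenspace of $\zeta$ onto that of $\zeta+\omega\cdot l$. Choose one eigenvalue in each class modulo $\omega\cdot\Z^\nu$, and an orthonormal basis of its eigenspace. Call all these functions $\Phi_j$, and their eigenvalues $\zeta_j$. We normalize the measure on $\T^\nu$ to have mass one. The $\Phi_j$ satisfy \eqref{floquet}, and the functions $e^{\im l\cdot\phi}\Phi_j$ form an orthonormal basis of $L^2(\T^\nu;\cH)$.

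By \eqref{floquet}, the function $G_{ij}(\phi):=\langle\Phi_i(\phi),\Phi_j(\phi)\rangle_{\cH}$ satisfies
$$
G_{ij}(\phi+\omega t)=e^{\im(\zeta_j-\zeta_i)t}G_{ij}(\phi).
$$
Its Fourier coefficients therefore vanish unless $\omega\cdot l=\zeta_j-\zeta_i$. By our choice of the $\zeta_j$ this forces $l=0$. So $G_{ij}$ is constant, and the $\Phi_j(\phi)$ are orthonormal for every $\phi$.

Multiplication by $\Pi_J(\phi)$ is the orthogonal projector on the closed span of the $e^{\im l\cdot\phi}\Phi_j$, $j\in J$. So it belongs to $S'$. As $J$ increases, $\Pi_J\delta_{(0,a)}\to\delta_{(0,a)}$ in $\ell^2$, and by \eqref{decay} also in $\ell^1$. Hence $\Pi_J(\phi)e^{\im a\cdot x}\to e^{\im a\cdot x}$ for every $\phi$, and the $\Phi_j(\phi)$ are complete. Thus \eqref{eq} is reducible.

Finally, $\Pi_J(\phi)$ is continuous in $\phi$, so \eqref{ext} gives $\sup_J\|\Pi_J(0)\|_{s,s}<\infty$. Lemma \ref{riesz} concludes the proof.
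\end{proof}

\section{Measure estimates}\label{sec.meas}

\begin{lemma}\label{meas1}
The set $\mathcal E$ of Definition \ref{nr1} has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
We use the period $T$ as parameter, and let it vary in a compact subinterval of $(0,\infty)$. We have $\cM_I=Y(1)$, where
$$
\im\partial_\vartheta Y=T\,H_I(2\pi\vartheta)Y,\qquad Y(0)=1.
$$
So $\cM_I$ is analytic in $T$, and differentiation of this equation gives
$$
\im\,\cM_I^*\partial_T\cM_I=\int_0^1Y(\vartheta)^*H_I(2\pi\vartheta)Y(\vartheta)\,d\vartheta.
$$
By Rellich's theorem \cite[Ch.~II]{Kat}, the eigenvalues $e^{-\im\theta(T)}$ and normalized eigenvectors $w(T)$ of this unitary family can be chosen analytic in $T$. Then $\theta'=\langle w,\im\cM_I^*\partial_T\cM_Iw\rangle$, so $\theta'$ obeys the same upper and lower bounds as $H_I$.

For $k>j\ge j_0$ we have
$$
-C_1\le H_{[1,2^{j-2}]}\le\tfrac5{16}2^j+C_1,\qquad
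\tfrac34 2^j-C_1\le H_{(2^j,2^k]}\le\tfrac54 2^k+C_1.
$$
If $\theta_1$ and $\theta_2$ are eigenphases of these two truncations, the choice of $j_0$ gives
$$
1\le\theta_2'-\theta_1'\le C2^k.
$$
Hence the set where $\dist(\theta_2-\theta_1,2\pi\Z)<2^{-Mk}$ is covered by $C2^k$ intervals of length $2^{1-Mk}$. By (H1), for each $k$ there are at most $Ck2^{2d_0k}$ choices of $j$, $\theta_1$ and $\theta_2$.

It follows that the periods which violate the condition of Definition \ref{nr1} for infinitely many pairs, with a given $M$, form a set of dimension at most $(2d_0+1)/M$. The periods corresponding to $\mathcal E$ belong to this set for every $M$.
\end{proof}

\begin{lemma}\label{meas2}
The set $\Omega$ of Definition \ref{nr2} has full measure.
\end{lemma}

\begin{proof}
Fix $(l,a,b)$ with $l\ne0$, and an index $i$ with $|l_i|=|l|$. The two matrices of Definition \ref{nr2} are affine in $\omega_i$. Their derivatives are diagonal, with entries within $|l|/3$ of $0$ and of $l_i$ respectively. By min-max, the same bounds hold for the difference quotients of their ordered eigenvalues.

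So the difference between an eigenvalue of the second matrix and one of the first is monotone in $\omega_i$, with slope at least $1/3$ in modulus. Each matrix has size at most $r^n$. By Fubini's theorem, in a bounded region of $\R^\nu$ the condition fails on a set of measure at most $Cr^{2n}r^{-4n-1}$. This is summable over $(l,a,b)\in\Z^{\nu+2d}$, because $\nu+2d\le2n$. The Borel--Cantelli lemma gives the result.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th.torus}, \ref{th.abs} and \ref{th.qp}]
Theorem \ref{th.torus} follows from Proposition \ref{slow1}, Proposition \ref{periodic} with $\gamma=1$, and Lemma \ref{meas1}.

Under the assumptions of Theorem \ref{th.abs}, for every $s>0$ and $\gamma>1$,
$$
\|P_{>2E^\gamma}U(t,\phi)P_{\le E}\|\le E^{-\gamma s}\|U(t,\phi)\|_{s,s}E^s\le C_s\jt E^{-(\gamma-1)s}.
$$
So \eqref{slow} holds for every $\gamma>1$. Proposition \ref{periodic} gives reducibility, and it gives \eqref{bounded} if we choose $\gamma$ with $\gamma^2s\le s+\epsilon$. The dimension of $\mathcal E$ is given by Lemma \ref{meas1}.

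Theorem \ref{th.qp} follows from Proposition \ref{quasi} and Lemma \ref{meas2}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{cluster}}\label{app}

Consider a path of distinct points $a_0,\dots,a_p$ in the graph. Its \emph{rank} is the dimension of the space $F$ spanned by the steps $a_{i+1}-a_i$. We show by induction on $h$ that a path of rank at most $h$ has at most $m_h$ steps, where $m_h$ is bounded by a power of $N$. Clearly we can take $m_0=0$.

Let the path have rank $h$ and at least $m:=m_{h-1}+1$ steps. Each point $a_i$ belongs to a subpath with $m$ steps, and by the inductive assumption these steps span $F$. If $k=a_{j+1}-a_j$ is one of them, then
$$
2\langle a_j,k\rangle_g=\lambda_{a_{j+1}}-\lambda_{a_j}-|k|_g^2=O(N^2),\qquad|a_i-a_j|\le mN.
$$
So $|\langle a_i,k\rangle_g|\le CmN^2$.

Choose $h$ independent steps in this subpath. They are integer vectors, so the volume they span is bounded below by a constant depending only on $d$ and $g$. The vectors of the dual basis of $F$ therefore have norm at most $CN^{h-1}$. It follows that the orthogonal projection of $a_i$ on $F$ has norm at most $CmN^{d+1}$.

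This holds for every $i$, and $a_i-a_0\in F$. Hence $|a_i-a_0|\le CmN^{d+1}$. Since the points are distinct, we can take $m_h:=(CmN^{d+1})^d$.

Thus every component has diameter at most $Nm_d$ and cardinality at most $(2Nm_d+1)^d$. For $N\ge2$ both are bounded by a fixed power of $N$. \qed

\end{document}
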